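\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{definition*}{Definition}
\DeclareMathOperator{\HD}{HD}
\DeclareMathOperator{\BD}{BD}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\av}{av}
\newcommand{\hyp}{\mathrm{hyp}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\cH}{\mathcal H}

\title[Dimension of rational Julia sets]{On the hyperbolic dimension of rational Julia sets containing a continuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Julia set of a rational map has hyperbolic dimension larger than 1, unless it is a circle, an arc of a circle, or a purely unrectifiable Cantor set of finite length. So the theorem of Przytycki and Zdunik on polynomial Julia sets which are not totally disconnected holds for all rational maps, including those whose Julia set is disconnected or is the whole sphere.

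We prove also that whenever the hyperbolic dimension is at most 1, it equals the Hausdorff and box dimensions. No assumption on critical orbits is made.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $f:\widehat\C\to\widehat\C$ is a rational map of degree $d\ge2$ and $J$ is its Julia set. We write $\HD$ and $\BD$ for Hausdorff and box dimension, and $\cH^t$ for Hausdorff measure. The hyperbolic dimension $\HD_{\hyp}(J)\le \HD(J)$ is the supremum of the Hausdorff dimensions of the invariant expanding repellers contained in $J$. Circles are round circles on the sphere, and an \emph{arc} is a closed arc of a circle.

Przytycki and Zdunik \cite{PZ} proved that if $f$ is a polynomial and $J$ is not totally disconnected, then $\HD_{\hyp}(J)>1$ unless $J$ is a circle or an arc. This built on \cite{Z} and on Przytycki's theorem on simply connected attracting basins \cite{P06}. They conjectured that the same alternative holds for the Hausdorff dimension of every connected rational Julia set. For Jordan curves this is due to Hamilton \cite{H}; see also \cite{DSU} for a result under a hypothesis on the non-radial points.

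The conjecture was proved recently by Gao and Xu \cite{GX}. They obtain $\HD_{\hyp}(J)>1$, with the same two exceptions, when $J$ is connected and is not the sphere, and more generally when $f$ has a rotation domain or an invariant simply connected parabolic basin. These results rely on a Fatou component of a special kind. They do not cover general disconnected Julia sets, nor the hyperbolic dimension of $J=\widehat\C$.

Our approach begins with a theorem in which the Fatou set plays no role.

\begin{theorem}\label{thm:dim}
If $t:=\HD_{\hyp}(J)\le1$, then $\cH^t(J)<\infty$ and
$$\HD(J)=\BD(J)=t.$$
\end{theorem}

It is proved in Sections~\ref{sec:basic} and~\ref{sec:box}. Some restriction on $t$ is necessary, since Avila and Lyubich \cite{AL} found quadratic polynomials with $\HD_{\hyp}(J)<\HD(J)=2$. In Section~\ref{sec:rigid} we deduce our main result.

\begin{theorem}\label{thm:main}
Let $f$ be a rational map of degree at least $2$ whose Julia set is not totally disconnected. Then either $J$ is a circle or an arc, or $\HD_{\hyp}(J)>1$.
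\end{theorem}

In fact the topological hypothesis can be removed. Recall that a set is \emph{purely unrectifiable} if it meets every rectifiable curve in a set of zero length.

\begin{theorem}\label{thm:tri}
For every rational map of degree at least $2$, exactly one of the following holds:
\begin{enumerate}
\item $\HD_{\hyp}(J)>1$;
\item $J$ is a circle or an arc;
\item $J$ is a purely unrectifiable Cantor set with $\cH^1(J)<\infty$.
\end{enumerate}
\end{theorem}

By David's theorem \cite{D}, purely unrectifiable compact sets of finite length have zero analytic capacity. Arcs and compact sets of dimension larger than 1 have positive analytic capacity. So we obtain a description of the Julia sets removable for bounded holomorphic functions.

\begin{corollary}
A Julia set $J\subset\C$ has positive analytic capacity if and only if it is a circle or an arc, or $\HD_{\hyp}(J)>1$.
\end{corollary}

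{\bf Remark.} The main tool is a Schwarz lemma: a conformal measure of exponent $t\le1$ defines a distance which $f$ does not increase (Lemma~\ref{lem:schwarz}). This distance is a two-point version of Nayatani's metric for Kleinian groups \cite{N}. The partial fraction inequality behind the lemma was used by Gao and Xu \cite[Lemma 3.4]{GX} for two orbits in a rotation domain. Here we integrate it against the measure and apply it to arbitrary pairs of points. We combine it with the fact, taken from Brezis and Nirenberg \cite{BN}, that a circle-valued map of small mean oscillation has degree zero. No theorem of \cite{PZ} or \cite{GX} is used, and standard facts on iteration can be found in \cite{Mi}.

\section{Basic notions, a Schwarz lemma and finiteness of Hausdorff measure}\label{sec:basic}

We use the chordal distance $\sigma(z,w)=|z-w|/\sqrt{(1+|z|^2)(1+|w|^2)}$, its open balls $B(x,r)$, and the corresponding norm $f^\#$ of the derivative. Spherical area is normalized so that $|B(x,r)|=r^2$ for $r\le 1$, and $\av$ denotes the average with respect to area. For each $y\in\widehat\C$ fix a rotation $T_y$ of the sphere with $T_y(y)=\infty$. Then $|T_y(z)|\le1/\sigma(z,y)$ and
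$$k_y(z,w):=|T_y(z)-T_y(w)|=\frac{\sigma(z,w)}{\sigma(z,y)\sigma(w,y)}.$$

\begin{definition*}
A non-zero finite Borel measure $m$ on $\widehat\C$ is \emph{$t$-subconformal} if
$m(f(E))\le\int_E(f^\#)^t\,dm$
for every Borel set $E$ on which $f$ is injective. It is \emph{$t$-conformal} if equality always holds.
\end{definition*}

\begin{thmA}[Denker and Urba\'nski \cite{DU}, Przytycki \cite{P93}; see also \cite{P99}]
The number $t=\HD_{\hyp}(J)$ is positive, and there is a $t$-conformal probability measure on $J$.
\end{thmA}

In this section and the next, $0<t\le1$ and $m$ is any $t$-subconformal measure, not necessarily carried by $J$. Positive constants $C,c$ depend only on $f,t,m$ and may change from line to line. We often use $(\sum x_i)^t\le\sum x_i^t$ for $x_i\ge 0$.

The measure $m$ is subconformal for each iterate $F=f^n$. So $F$ maps null sets to null sets, its critical values have measure zero, and for Borel $g\ge0$
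\begin{equation}\label{eq:transfer}
\int\sum_{y\in F^{-1}(a)}\frac{g(y)}{F^\#(y)^t}\,dm(a)\le\int g\,dm.
\end{equation}
Every open set meeting $J$ has positive measure. Indeed, its images cover the sphere apart from exceptional points, and these are critical values.

Fix a repelling periodic point $p$ which is not a critical value of $f$, and put
$$A=\{p\}\cup f^{-1}(p),\qquad 2\le\#A\le d+1.$$

\begin{lemma}\label{lem:thick}
For every $N\ge1$ there is $c_N>0$ with the following property. For $a\in A$ and $0<\eta\le1$, the ball $B(a,\eta)$ contains compact sets $V_1,\dots,V_N$ with mutual distances at least $2c_N\eta$ and with $m(V_j)\ge c_N\eta^t$.
\end{lemma}

\begin{proof}
Let $\lambda$ be the multiplier of $p$, and $\phi$ the local inverse of the return map at $p$. In a small linearizing neighbourhood of $p$ choose $N$ disjoint closed discs whose interiors meet $J$. They have positive measure. Up to constants depending on $N$, their images under $\phi^k$ lie within $|\lambda|^{-k}$ of $p$, are $|\lambda|^{-k}$ apart, and have measure at least $|\lambda|^{-kt}$. Take $|\lambda|^{-k}$ comparable to a small multiple of $\eta$. For $a\ne p$ apply in addition the branch of $f^{-1}$ sending $p$ to $a$.
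\end{proof}

Define
$$\delta(z,w)=\int k_y(z,w)^t\,dm(y)\in[0,\infty].$$

\begin{lemma}[Schwarz lemma]\label{lem:schwarz}
Let $F=f^n$. If $F(z)$ and $F(w)$ are not atoms of $m$, then $\delta(F(z),F(w))\le\delta(z,w)$.
\end{lemma}

\begin{proof}
If $a$ is not a critical value of $F$, then $T_a\circ F$ has simple poles at the points of $F^{-1}(a)$. Comparing principal parts gives
\begin{equation}\label{eq:pf}
T_a\circ F=\mathrm{const}+\sum_{y\in F^{-1}(a)}b_yT_y,\qquad |b_y|=1/F^\#(y).
\end{equation}
Hence $k_a(F(z),F(w))^t\le\sum_y k_y(z,w)^t/F^\#(y)^t$ for $m$-almost every $a$. Integrate and use \eqref{eq:transfer}.
\end{proof}

For $b\in A\setminus\{p\}$ choose a M\"obius map $M_b$ with a zero at $p$ and a pole at $b$, and put $u_b=M_b/|M_b|$. The gradient of $u_b$ is at most $C/\sigma(\cdot,A)$.

\begin{lemma}\label{lem:lip}
For $z,w\notin A$ we have $|u_b(z)-u_b(w)|\le C\delta(z,w)$.
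\end{lemma}

\begin{proof}
Put $q=\sigma(z,w)$ and $s=\min_{a\in A}\max\{\sigma(z,a),\sigma(w,a)\}$, so that $q\le2s$. If $a$ attains the minimum, then $k_y(z,w)\ge q/(4s^2)$ for $y\in B(a,s)$. Lemma~\ref{lem:thick} gives $\delta(z,w)\ge c(q/s)^t\ge cq/s$.

On the other hand, $|u_b(z)-u_b(w)|\le Cq/s$. This is trivial if $q>s/2$. Otherwise the shortest path from $z$ to $w$ stays at distance at least $s/2$ from $A$, and we use the gradient bound.
\end{proof}

For a ball $B=B(\xi,s)$ with $s\le 1$, a finite measure $\mu$ and a function $v$, write
$$K_B(y)=\Bigl(\frac{s}{s^2+\sigma(\xi,y)^2}\Bigr)^t,\qquad \Phi_\mu(B)=\int K_B\,d\mu,$$
$$\osc(v;B)=\av_{B\times B}|v(z)-v(w)|.$$
Since $\av_B\sigma(\cdot,y)^{-t}\le C(s+\sigma(\xi,y))^{-t}$, we have
\begin{equation}\label{eq:avk}
\av_{B\times B}k_y^t\le CK_B(y).
\end{equation}
Together with Lemmas~\ref{lem:schwarz} and~\ref{lem:lip}, this gives an estimate independent of $n$:
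\begin{equation}\label{eq:osc}
\osc(u_b\circ f^n;B)\le C\Phi_m(B).
\end{equation}
Splitting the sphere into dyadic annuli, we also get
\begin{equation}\label{eq:dyadic}
\Phi_\mu(B)\le Cs^{-t}\sum_{j\ge0}4^{-jt}\mu(B(\xi,2^js)).
\end{equation}

Fix $r_0<1/10$ so small that no ball of radius $2r_0$ contains two points of $A$. Let $0<r\le r_0$. An \emph{$r$-disc at $x$} is a ball $D=B(x,\rho)$ with $r\le\rho\le2r$ whose boundary misses the countable set $\bigcup_{n\ge0} f^{-n}(A)$. Its \emph{test balls} are the balls $B(\xi,s)$ with $\xi\in\partial D$ and $0<s\le r$, and the balls $B(\xi,r)$ with $\xi\in\overline D$.

\begin{lemma}\label{lem:wind}
Let $D$ be an $r$-disc. If $\osc(u_b\circ f^n;B)<1$ for all $n\ge0$, all $b\in A\setminus\{p\}$ and all test balls $B$, then $D\cap J=\emptyset$.
\end{lemma}

\begin{proof}
Fix $n$ and $b$. Put $v=u_b\circ f^n$ and $U(\xi,s)=\av_{B(\xi,s)}v$. The function $U$ is continuous, and $U(\cdot,s)\to v$ uniformly on $\partial D$ as $s\to0$. Since $|v|=1$, on test balls we have $|U|\ge1-\osc(v;B)>0$. So $v|_{\partial D}$ is homotopic in $\C\setminus\{0\}$ to $U(\cdot,r)|_{\partial D}$, and the latter extends to $\overline D$ without zeros. Hence $M_b\circ f^n$ has winding number zero along $\partial D$.

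Let $N_n(a)$ be the number of solutions of $f^n=a$ in $D$, with multiplicity. By the argument principle, $N_n(b)=N_n(p)$ for all $b\in A$. For $n=0$ this forces $N_0(p)=0$, by the choice of $r_0$. Moreover
$$N_{n+1}(p)=\sum_{b\in f^{-1}(p)}N_n(b)=d\,N_n(p).$$
Thus $D$ contains no iterated preimage of $p$. These preimages are dense in $J$.
\end{proof}

\begin{lemma}\label{lem:circle}
Let $\varepsilon>0$ and let $\mu$ be a measure of total mass at most $\varepsilon r^t$. At every point $x$ there is an $r$-disc all of whose test balls satisfy $\Phi_\mu(B)\le C\varepsilon$.
\end{lemma}

\begin{proof}
For balls of radius $r$ the bound follows from $K_B\le r^{-t}$. Let $\nu$ be the image of $\mu$ under $\sigma(x,\cdot)$. Call $\rho$ bad if $\nu([\rho-s,\rho+s])>20\varepsilon s^t$ for some $s>0$. By Vitali's covering lemma, the bad set is covered by intervals of lengths $10s_i$ with $\sum s_i^t\le r^t/20$. Since $t\le1$, their total length is at most $r/2$.

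So there is an $r$-disc $D=B(x,\rho)$ with $\rho$ not bad. For $\xi\in\partial D$ we have $\mu(B(\xi,s))\le20\varepsilon s^t$ for all $s$, and \eqref{eq:dyadic} applies.
\end{proof}

\begin{proposition}\label{prop:lower}
For all $x\in J$ and $0<r\le r_0$ we have $\Phi_m(B(x,r))\ge c$. Consequently
\begin{equation}\label{eq:Hm}
\cH^t(E)\le Cm(E)\qquad\text{for every Borel set }E\subset J.
\end{equation}
\end{proposition}

\begin{proof}
Put $\varepsilon=\Phi_m(B(x,r))$ and $\mu=m|_{B(x,4r)}$. The mass of $\mu$ is at most $17\varepsilon r^t$. Take an $r$-disc $D$ at $x$ from Lemma~\ref{lem:circle}. For a test ball $B=B(\xi,s)$ and $y\notin B(x,4r)$ we have $\sigma(\xi,y)\ge\sigma(x,y)/2$, so $K_B(y)\le5K_{B(x,r)}(y)$. Hence $\Phi_m(B)\le C\varepsilon$ on all test balls. Since $x\in D\cap J$, Lemma~\ref{lem:wind} and \eqref{eq:osc} imply $C\varepsilon\ge1$.

By \eqref{eq:dyadic},
$$\limsup_{r\to0}\Phi_m(B(x,r))\le C\limsup_{r\to0}r^{-t}m(B(x,r)).$$
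So the upper $t$-density of $m$ is at least $c$ at every point of $J$. The density theorem \cite[Theorem 6.9]{Ma} gives \eqref{eq:Hm}.
\end{proof}

With Theorem A, this proves that $\cH^t(J)<\infty$ and $\HD(J)=t$ in Theorem~\ref{thm:dim}. Only this part of that theorem is needed in Section~\ref{sec:rigid}.

\section{Box dimension and the end of the proof of Theorem~\ref{thm:dim}}\label{sec:box}

The quantity $\Phi_m(B)$ also sees mass lying far from $B$. To remove this contribution we use that distant poles in \eqref{eq:pf} produce a holomorphic function.

\begin{proposition}\label{prop:box}
For every $\kappa>0$ there is $R_\kappa>0$ such that $m(B(x,R))>R^{t+\kappa}$ for all $x\in J$ and $0<R<R_\kappa$.
\end{proposition}

\begin{proof}
Put $\alpha=\kappa/(2t)$ and fix an integer $N>\max\{8,64/\alpha\}$. Constants $C_N$ may depend also on $N$. Below, ``$R$ small'' refers only to $f,t,m,\kappa$.

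Suppose that $\mu=m|_{B(x,R)}$ has mass at most $R^{t+\kappa}$. This equals $\varepsilon r^t$, where $r=R^{1+\alpha}$ and $\varepsilon=R^{\kappa/2}$. Take an $r$-disc at $x$ from Lemma~\ref{lem:circle}. Fix one of its test balls $B\subset B(x,3r)$ and an iterate $F=f^n$. We shall show that $\osc(u_b\circ F;B)<1$ for all $b$ if $R$ is small. By Lemma~\ref{lem:wind}, this gives $x\notin J$.

\smallskip
\emph{Step 1: choice of a pole.} Choose $\eta\in(0,1]$ so that $\sigma(F,A)<\eta$ on exactly half of the area of $B$. For some $a_0\in A$, the set $Z=\{z\in B:\sigma(F(z),a_0)<\eta\}$ has area at least $|B|/(2d+2)$.

Take $V_1,\dots,V_N\subset B(a_0,\eta)$ from Lemma~\ref{lem:thick}. For some $j$ the set
$$W=\{z\in B(x,R):\sigma(F(z),V_j)<c_N\eta\}$$
has area at most $R^2/N$, since the $N$ sets of this form are disjoint. Apply \eqref{eq:transfer} to the functions $1$, $1_{B(x,R)}$ and $K_B1_{B(x,R)}$. As $m(V_j)\ge c_N\eta^t$, Chebyshev's inequality yields a regular value $a\in V_j$ of $F$ for which the coefficients in \eqref{eq:pf} satisfy
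\begin{equation}\label{eq:three}
\sum|\eta b_y|^t\le C_N,\qquad
{\sum}'|\eta b_y|^t\le C_N\varepsilon r^t,\qquad
{\sum}'|\eta b_y|^tK_B(y)\le C_N\varepsilon.
\end{equation}
Here the primed sums run over $y\in F^{-1}(a)\cap B(x,R)$. Write
$$G:=\eta\,T_a\circ F=H+e,\qquad e={\sum}'\eta b_yT_y.$$
The function $H$ is holomorphic in $B(x,R)$.

\smallskip
\emph{Step 2: $G$ is almost constant on $B$.} The second bound in \eqref{eq:three} gives $\av_{B(x,R)}|e|^t\le C_N\varepsilon$. Also $|G|\le1/c_N$ on $B(x,R)\setminus W$. So for small $R$,
\begin{equation}\label{eq:most}
|H|\le1+1/c_N\quad\text{on $B(x,R)$ outside a set of area at most $2R^2/N$.}
\end{equation}
For $z,w\in B(x,R/2)$ and $y\notin B(x,R)$ we have $k_y(z,w)\le4/R$. Hence the first bound in \eqref{eq:three} gives $|H(z)-H(w)|\le C_N/R$. Since $N>8$, \eqref{eq:most} now implies $|H|\le C_N/R$ on $B(x,R/2)$.

Apply the sub-mean inequality to $\log^+|H|$ on $B(z,R/4)$, for $z\in B(x,R/4)$. The exceptional set in \eqref{eq:most} occupies at most a fraction $32/N$ of this ball. Therefore $|H|\le C_NR^{-32/N}$ on $B(x,R/4)$. By Cauchy's estimate, $H$ varies on $B(x,3r)$ by at most $C_NR^{\alpha-32/N}\le C_NR^{\alpha/2}$. Using \eqref{eq:avk} and the third bound in \eqref{eq:three} for $e$, we conclude that
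\begin{equation}\label{eq:G}
\av_{B\times B}|G(z)-G(w)|^t\le C_N(\varepsilon+R^{\alpha t/2})\le C_NR^{\kappa/4}.
\end{equation}

\smallskip
\emph{Step 3: return to $u_b$.} Fix $0<\theta<1/32$. For $R$ small, depending also on $\theta$, \eqref{eq:G} provides $w\in Z$ such that $|G(z)-G(w)|\le\theta$ for all $z\in B$ outside a set of area $\theta|B|$. For such $z$ put $q=\sigma(F(z),F(w))$. Since $\sigma(F(w),a)\le2\eta$,
$$\theta\ge\eta\,k_a(F(z),F(w))\ge\frac{q}{2(q+2\eta)},$$
and so $q\le8\theta\eta$.

Thus $F$ maps all but a fraction $\theta$ of $B$ into a closed ball of radius $8\theta\eta$. By the choice of $\eta$, this ball contains a point at distance at least $\eta$ from $A$. So the whole ball is at distance at least $\eta/2$ from $A$, and $u_b$ varies on it by at most $C\theta$. Hence $\osc(u_b\circ F;B)\le C\theta$, which is less than 1 for a suitable fixed $\theta$.
\end{proof}

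Now take $m$ from Theorem A. For small $R$, a $2R$-separated subset of $J$ has at most $R^{-t-\kappa}$ points. So the upper box dimension of $J$ is at most $t$, and Theorem~\ref{thm:dim} is proved.

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:tri}}\label{sec:rigid}

We use the classical fact that a continuum of finite length is the image of a rectifiable path; in particular it is locally connected. In view of Theorem~\ref{thm:dim}, both theorems follow from the next statement.

\begin{proposition}\label{prop:rigid}
If $\HD_{\hyp}(J)\le1$ and $J$ meets a rectifiable curve in a set of positive length, then $J$ is a circle or an arc.
\end{proposition}

We keep these assumptions until the end of the section. Then $0<\cH^1(J)<\infty$, and by change of variables $\cH^1|_J$ is $1$-conformal. In particular its support is $J$.

\begin{lemma}\label{lem:01}
\begin{enumerate}
\item[(a)] Up to a set of zero length, $J$ is covered by countably many rectifiable curves.
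\item[(b)] If $X\subset J$ is compact, $\cH^1(X)>0$ and $f^q(X)\subset X$ for some $q\ge1$, then $X=J$.
\item[(c)] $J$ is connected or totally disconnected.
\item[(d)] $f$ has no rotation domains.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y\subset J$ be a Borel set with $f^{-q}(Y)\subset Y$ and $\cH^1(Y)>0$. Then $\cH^1|_Y$ is $1$-subconformal for $f^q$, so \eqref{eq:Hm} gives $\cH^1(J\setminus Y)=0$. We apply this observation three times.

For (a), take as $Y$ the union of all iterated preimages of a rectifiable subset of positive length. For (b), take $Y=J\setminus X$, which has positive length if it is non-empty.

For (c), let $X$ be a component of $J$ with more than one point. Then $X$ and $Y=\bigcup_{n\ge1}f^{-n}(X)$ have positive length, so they intersect. Hence $f^q(X)\subset X$ for some $q\ge1$, and $X=J$ by (b).

If $\Omega$ is a rotation domain, then $\partial\Omega$ contains a non-degenerate continuum. So $J$ is connected, $\Omega$ is a Siegel disc, and $\partial\Omega=J$ by (b). As $J$ is locally connected, the linearizing map extends continuously and maps the unit circle onto $J$. Then every orbit in $J$ is dense in $J$, which is absurd for a periodic orbit.
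\end{proof}

Since $J\ne\widehat\C$, we may assume that $\infty\notin J$. Let $\ell$ be Euclidean length on $J$. By Lemma~\ref{lem:01}(a) and the theory of rectifiable sets \cite[Chapters 15 and 16]{Ma}, there is a Borel field $\tau$ of unit tangent vectors on $J$ such that $\ell$-almost every $x$ has the following properties:
\begin{itemize}
\item the image $\ell_r$ of $\ell/r$ under $y\mapsto(y-x)/(r\tau(x))$ converges vaguely to Lebesgue measure on $\R$ as $r\to0$;
\item $x$ is a Lebesgue point of $\tau^2$ with respect to $\ell$;
\item $f'(x)\ne0$ and $\tau(f(x))=\pm\tau(x)f'(x)/|f'(x)|$.
\end{itemize}
Call $x$ \emph{regular} if these hold at every point of its forward orbit. Almost every point is regular, and for almost every $a$ all iterated preimages of $a$ are regular.

At a regular point, $\ell_r(\{|\zeta|<s\})\le C_xs$ for all $r$ and $s$. So the tails of integrals of $O(|\zeta|^{-2})$ functions against $\ell_r$ are uniformly small.

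\begin{lemma}\label{lem:flat}
Let $x$ be regular and let $L\subset\C\setminus\R$ be compact. Then $x+r\tau(x)L$ is disjoint from $J$ for all small $r$.
\end{lemma}

\begin{proof}
Otherwise $y_k=x+r_k\tau(x)z_k\in J$ for some $r_k\to0$ and $z_k\to z\notin\R$. Fix $\theta>0$ and apply Proposition~\ref{prop:lower} to $\cH^1|_J$ at $y_k$ with radius $\theta r_k$. The Euclidean and chordal metrics are comparable on $J$, so
$$c\le\int\frac{\theta\,d\ell_{r_k}(\zeta)}{\theta^2+|z_k-\zeta|^2}\longrightarrow\int_\R\frac{\theta\,d\zeta}{\theta^2+|z-\zeta|^2}\le\frac{\pi\theta}{|\operatorname{Im}z|}.$$
This is false for small $\theta$.
\end{proof}

The next lemma compares the dynamics on the two sides of the tangent line.

\begin{lemma}\label{lem:reflect}
Let $x$ be regular, $r_k\to0$, and $g_k(z)=f^{n_k}(x+r_k\tau(x)z)$. If $\inf_k g_k^\#(i)>0$, then $J$ is contained in a circle.
\end{lemma}

\begin{proof}
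Normalize so that $x=0$ and $\tau(x)=1$. By Lemma~\ref{lem:flat} and Montel's theorem, we may assume that $g_k\to g$ locally uniformly on $\C\setminus\R$. The limit is non-constant on the upper half-plane.

Fix $z\notin\R$ and a large $k$. Write $F=f^{n_k}$, $r=r_k$ and $h_{k,a}=1/(g_k-a)$. For almost every $a\in J$, all $y\in F^{-1}(a)$ satisfy $\tau(a)/F'(y)=\pm\tau(y)/|F'(y)|$. Differentiating the partial fraction expansion of $1/(F-a)$ gives
$$-\tau(a)h_{k,a}'(z)=\sum_{y\in F^{-1}(a)}\frac{\pm\tau(y)}{|F'(y)|}\,\frac{r}{(rz-y)^2}.$$
Subtract the complex conjugate of the same identity at $\bar z$; the signs are the same in both. Taking absolute values, integrating in $a$ and changing variables, we get
$$\int\Bigl||h_{k,a}'(z)|-|h_{k,a}'(\bar z)|\Bigr|\,d\ell(a)\le
\int\Bigl|\frac{\tau(r\zeta)^2}{(z-\zeta)^2}-\frac1{(z-\bar\zeta)^2}\Bigr|\,d\ell_r(\zeta).$$
The right side tends to 0 as $k\to\infty$. Indeed, the supports of $\ell_r$ stay away from $z$ and $\bar z$ by Lemma~\ref{lem:flat}, the point $0$ is a Lebesgue point of $\tau^2$, and $\zeta=\bar\zeta$ on the support of the limit measure. By Fatou's lemma,
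\begin{equation}\label{eq:sym}
\Bigl|\Bigl(\frac1{g-a}\Bigr)'(z)\Bigr|=\Bigl|\Bigl(\frac1{g-a}\Bigr)'(\bar z)\Bigr|\qquad\text{for almost every }a\in J.
\end{equation}

In particular, $g$ is non-constant on the lower half-plane too. Since $z\mapsto g(\bar z)$ is anti-meromorphic, we can choose $z$ so that $g(z)$ and $g(\bar z)$ are finite and distinct, and $g'(z)g'(\bar z)\ne0$. Then \eqref{eq:sym} says that $|a-g(z)|/|a-g(\bar z)|$ equals a positive constant for almost every $a\in J$. By continuity this holds on all of $J$, so $J$ lies on a circle of Apollonius.
\end{proof}

\begin{lemma}\label{lem:exist}
There are $x$, $r_k$ and $n_k$ satisfying the assumptions of Lemma~\ref{lem:reflect}.
\end{lemma}

\begin{proof}
Take a regular point $x$ which is not preperiodic, and put $z_r=x+ir\tau(x)$. By Lemma~\ref{lem:flat}, for $0<r\le r_1$ these points lie in one Fatou component $\Omega$, and $\sigma(z_r,J)\asymp r$. By Sullivan's theorem, $\Omega$ is eventually periodic. Each iterate is conformal at $x$ and respects tangents. So, replacing $x$ by an image, changing the sign of $\tau(x)$ if necessary and passing to an iterate of $f$, we may assume that $f(\Omega)=\Omega$.

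By Lemma~\ref{lem:01}(d), $f^n$ converges on $\Omega$ to an attracting or parabolic fixed point $z_*$. An orbit in $J$ can converge to $z_*$ only by landing on it. Hence $f^{n_k}(x)\to x_*\ne z_*$ for some $n_k\to\infty$. We pass to subsequences freely, and look for $r_k\to0$ with $r_k(f^{n_k})^\#(z_{r_k})$ bounded below.

\smallskip
\emph{Case 1: $J$ is totally disconnected.} Then $\Omega=\widehat\C\setminus J$. Let $X$ be the union of $J$, the point $z_*$, and the forward orbits of the critical points and of $\infty$. This set is compact and totally disconnected.

The curves $\{f^{n_k}(z_r):0\le r\le r_1\}$ converge in the Hausdorff metric to a continuum containing $x_*$ and $z_*$. This continuum contains a point $w\notin X$. Choose $r_k>0$ with $f^{n_k}(z_{r_k})\to w$. Then $r_k\to0$, since $f^n\to z_*$ uniformly on compact subsets of $\Omega$.

On a fixed disc about $w$ disjoint from $X$, consider the branch of $f^{-n_k}$ taking $f^{n_k}(z_{r_k})$ to $z_{r_k}$. It is univalent and omits $\infty$ and $x$. Koebe's $1/4$ theorem gives the required bound.

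\smallskip
\emph{Case 2: $J$ is connected.} Now $\Omega$ is simply connected and $\partial\Omega=J$ by Lemma~\ref{lem:01}(b). A Riemann map $\psi:\D\to\Omega$ extends continuously to $\overline\D$. We have $f\circ\psi=\psi\circ S$ for a finite Blaschke product $S$ of degree at least 2, whose Denjoy--Wolff point $\omega\in\overline\D$ satisfies $\psi(\omega)=z_*$.

The hyperbolic density of $\Omega$ is comparable to $1/\sigma(\cdot,J)$. So the segment $z_r$, parametrized by $-\log r$, is a quasi-geodesic. By the Morse lemma, $w_r=\psi^{-1}(z_r)$ tends non-tangentially to a point $\zeta\in\partial\D$, and $\psi(\zeta)=x$. We may assume that $S^{n_k}(\zeta)\to\zeta_*$. Then $\psi(\zeta_*)=x_*$, so $\zeta_*\ne\omega$.

All orbits in the Fatou set of $S$ tend to $\omega$ or $1/\bar\omega$. Hence $\zeta\in J(S)$. Also, the critical points of $S$ lie off $\partial\D$, so some disc about $\zeta_*$ misses their orbits and the orbit of $\infty$. Put $s_k=1/|(S^{n_k})'(\zeta)|$. By Koebe's theorem, for a fixed small $\theta>0$ the map $S^{n_k}$ is univalent with bounded distortion on $\{|w-\zeta|<2\theta s_k\}$. Since $\zeta\in J(S)$, we have $s_k\to0$.

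Choose $r_k\to0$ with $|w_{r_k}-\zeta|=\theta s_k$. As the approach is non-tangential, $1-|w_{r_k}|\asymp s_k$. Therefore $(1-|w_{r_k}|)|(S^{n_k})'(w_{r_k})|$ is bounded below. By the Schwarz--Pick lemma, $S^{n_k}(w_{r_k})$ then stays in a compact subset of $\D$. Applying $\psi$, we see that the hyperbolic derivative of $f^{n_k}$ at $z_{r_k}$ is bounded below and that $f^{n_k}(z_{r_k})$ stays in a compact subset of $\Omega$. The hyperbolic density at $z_{r_k}$ is comparable to $1/r_k$, and the required bound follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rigid}]
By Lemmas~\ref{lem:reflect} and~\ref{lem:exist}, we may change coordinates so that $J\subset\widehat\R=\R\cup\{\infty\}$. If $J$ is connected, we are done. By Lemma~\ref{lem:01}(c), it remains to exclude that $J$ is a Cantor set.

In that case $f$ is real, since it maps infinitely many real points to real points. Call the components of $\widehat\R\setminus J$ \emph{gaps}. There are infinitely many of them, their closures are disjoint, and $f$ induces a map $f_*$ of the set of gaps into itself.

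Let $I$ be a gap whose closure contains no critical value of $f^n$. Each branch of $f^{-n}$ near $\overline I$ is real at the endpoints of $I$, so it is real on $I$ and maps $I$ onto a gap. Taking $n=1$, we see that all but finitely many gaps have at least two preimages under $f_*$. Hence the set of all gaps is not a finite union of forward $f_*$-orbits, because in such a union only finitely many elements have two preimages.

On the other hand, the gaps whose closures meet the forward orbits of the critical values do form a finite union of forward $f_*$-orbits. So some gap $I$ has closure disjoint from these orbits. Then $Y=\bigcup_{n\ge0}f^{-n}(I)$ is contained in $\widehat\R\setminus J$, and $f^{-1}(Y)\subset Y$. Spherical length on $Y$ is thus a finite $1$-subconformal measure which gives no mass to $J$. By \eqref{eq:Hm}, $\cH^1(J)=0$, a contradiction.
\end{proof}

\section{Final remarks and questions}

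\noindent COMMENT 1. Case (3) of Theorem~\ref{thm:tri} includes sets of dimension exactly 1. Indeed, the dimensions of the Cantor Julia sets of quadratic polynomials take all values in $(0,2)$; see the introduction of \cite{Y}. By Theorem~\ref{thm:dim}, those of dimension 1 have finite length, so they fall under case (3).

\medskip
\noindent COMMENT 2. The Schwarz lemma uses $t\le1$ through the subadditivity of $x\mapsto x^t$, and our method gives no equality of dimensions above this value.

\smallskip
{\bf Question.} Are there rational maps with $\HD_{\hyp}(J)<\HD(J)$ and with $\HD_{\hyp}(J)$ arbitrarily close to 1?

\medskip
\noindent COMMENT 3. We do not know whether Proposition~\ref{prop:box} can be improved to $m(B(x,R))\ge cR^t$. For $t\le1$, this would show that $J$ has finite upper Minkowski content in dimension $t$.

\end{document}
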